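\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tg}{\tilde g}
\newcommand{\vt}{\vartheta}

\begin{document}
\title{Stability and well-posedness of the Bartnik boundary problem at Kerr spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a Kerr spacetime with arbitrary rotation $|a|\le m$ and a surface enclosing the sphere $r=2m$. We prove that the second variation of the ADM energy, with the Bartnik boundary data fixed, is positive modulo gauge. No symmetry is imposed on the surface or on the deformations. As an application, we show that all Bartnik data near the Kerr data admit a stationary vacuum extension, locally unique up to isometry. The radius $2m$ cannot be lowered.
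\end{abstract}
\maketitle

\section{Introduction}

The Bartnik quasi-local mass of a compact initial data set is the infimum of the ADM mass over its admissible asymptotically flat extensions (cf. [B1], [B2]). An extension $(M,g,K)$ is attached to the body along $\Sigma=\partial M$, where it has to match the Bartnik boundary data
\begin{equation}\label{data}
(\gamma,H,P,\omega).
\end{equation}
Here $\gamma$ is the induced metric, $H$ is the mean curvature for the unit normal $\nu$ pointing into $M$, $P=\tr_\Sigma K$, and $\omega=K(\nu,\cdot)|_{T\Sigma}$.

Bartnik conjectured that the infimum is attained by a slice of a stationary vacuum spacetime. The metric of such a spacetime has the form
\begin{equation}\label{adm}
g^{(4)}=-N^2dt^2+g_{ij}(dx^i+X^idt)(dx^j+X^jdt),\qquad N>|X|,
\end{equation}
with $g,N,X$ independent of $t$. The conjecture thus leads to a boundary value problem (BVP): solve $Ric_{g^{(4)}}=0$ with the data \eqref{data} prescribed. An proved in [An] that this BVP is elliptic. Ellipticity leaves a finite dimensional obstruction to solving it, and does not tell us whether a solution has least energy.

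The basic rotating solution is the Kerr metric with mass $m>0$ and angular momentum $ma$, $|a|\le m$. We use Boyer--Lindquist coordinates $(t,r,\vt,\phi)$. The Killing field $\partial_t$ fails to be timelike in the ergoregion, which reaches the radius $r=2m$ at the equator whenever $a\ne0$. So the natural question is:
\begin{equation}\label{question}
\textit{Is Bartnik's problem stable and well-posed at Kerr in the region } r>2m\,?
\end{equation}
We show that the answer is yes, for all $|a|\le m$.

Throughout, $M$ is a closed exterior region in the slice $\{t=0,\ r>2m\}$ with smooth connected compact boundary $\Sigma$. We call a decaying deformation $(h,k)$ of $(g,K)$ \emph{admissible} if it solves the linearized vacuum constraints and preserves \eqref{data} to first order. The second variation $Q(h,k)$ of the ADM energy is defined in \S2. It is the canonical energy of the deformation (cf. [HW]). Our main theorem is the following.

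\begin{theorem}\label{main}
Let $m>0$ and $|a|\le m$. Then $Q(h,k)\ge0$ for every admissible deformation on $M$. If $Q(h,k)=0$, then $(h,k)$ is obtained by moving the slice inside the Kerr spacetime along a vector field that vanishes on $\Sigma$.
\end{theorem}

The form $Q$ does not depend on how the lapse and shift are deformed. In \S3 we use this freedom to set up an auxiliary BVP for their deformations. In \S4 we show that on its solutions $Q$ is a sum of bulk terms along the principal rays of Kerr and an explicit boundary term, and that this sum is positive for spheres just outside $r=2m$. The auxiliary BVP is solved in \S5, and we pass to general surfaces in \S6. In \S7 we combine Theorem \ref{main} with the ellipticity result of [An] to obtain:

\begin{theorem}\label{exist}
Let $m>0$, $|a|\le m$, $l\ge3$, and let $\Sigma$ be diffeomorphic to $S^2$. There is a neighborhood $\mathcal O$ of the Kerr boundary data in
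$$\mathbf B=Met^{l,\epsilon}(\Sigma)\times [C^{l-1,\epsilon}(\Sigma)]^2\times\wedge_1^{l-1,\epsilon}(\Sigma)$$
such that each element of $\mathcal O$ is the Bartnik data of a stationary vacuum metric on $\mathbb R\times M$. This metric is close to Kerr in $C^{l,\epsilon}_\delta$ and depends smoothly on the data. Any stationary vacuum metric sufficiently close to Kerr in $C^{l+2,\epsilon}_\delta$ agrees with the member of this family that has the same data, up to a time-independent diffeomorphism fixing $\Sigma$.
\end{theorem}

In particular both theorems hold outside each sphere $r=r_0>2m$. If $a\neq0$ and $r_0\le 2m$, then $\partial_t$ is not timelike on the whole sphere and the BVP is no longer elliptic. For $r_0<2m$ the exterior is not even a local mass minimizer, by a theorem of Hirsch and Huang [HH]. We do not treat surfaces that avoid the ergoregion but enter the ball $r\le 2m$. Also, Theorem \ref{main} concerns the second variation, and we make no claim about minimization on the nonlinear constraint set.

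Static extensions were constructed in [Mi], [AH1], [AAEH]. For the stationary problem, Ellithy [E] proved local well-posedness near Schwarzschild spheres, which covers Kerr when $a/m$ is small. An and Huang [AH2] introduced strict stability for static metrics and verified it for Euclidean exteriors. They showed that it passes to smaller exteriors and removes the kernel of the boundary map, and \S6 and \S7 follow this strategy. Positive energies for \emph{axisymmetric} perturbations of Kerr are known (cf. [DA], [Gu]). To our knowledge, Theorems \ref{main} and \ref{exist} are the first results of their kind that need neither symmetry nor slow rotation.

The congruence in \S2.3 is classical (cf. [P]). Its use here was suggested by the Harrison transformation argument of Radu and of Huang, Li, Li and Zhu (cf. [HLLZ]). Fixing the lapse by prescribing the expansion of a family of rays goes back to Geroch and to Jezierski and Kijowski [JK].

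\section{Background}

Fix $\frac12<\delta<1$ and $0<\epsilon<1$. We write $C^{l,\epsilon}_\delta$ for the weighted H\"older space of time-independent tensor fields that decay like $r^{-\delta}$, each derivative gaining one power of $r$. The intersection over all $l$ is $C^\infty_\delta$. Admissible deformations are taken in $C^\infty_\delta\times C^\infty_{\delta+1}$. A deformation of \eqref{adm} is written $h^{(4)}=(h,v,Y)$, where $h,v,Y$ are the variations of $g,N,X$, and a prime denotes variation along $h^{(4)}$. Products of 1-forms are symmetrized.

\subsection{The Hamiltonian}
The slice $t=0$ of \eqref{adm} has second fundamental form $K_*=-\frac1{2N}L_Xg$. Put $D(K)=|K|^2-(\tr K)^2$, and let $\bar H,\bar P,\bar\omega$ be the boundary data of Kerr. For metrics that induce the Kerr metric $\gamma$ on $\Sigma$, define
\begin{gather*}
\mathcal S(g^{(4)})=16\pi E(g)-\int_MN\big(R_g+D(K_*)\big)+2\int_\Sigma\big[N(H-\bar H)+\bar\omega(X^T)-\bar PX^\perp\big],\\
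\mathcal H(g,K;N,X)=\mathcal S(g^{(4)})+\int_MN\,D(K-K_*).
\end{gather*}
Here $E$ is the ADM energy and $X=X^T+X^\perp\nu$. The ADM flux and the integral of the scalar curvature are combined before the limit $r\to\infty$ is taken. Integration by parts gives
\begin{equation}\label{RT}
\begin{split}
\mathcal H={}&16\pi E-\int_M\big[N(R_g-D(K))+2\langle X,\dv K-d\tr K\rangle\big]\\
&+2\int_\Sigma\big[N(H-\bar H)-(\omega-\bar\omega)(X^T)+(P-\bar P)X^\perp\big].
\end{split}
\end{equation}
This is the Regge--Teitelboim Hamiltonian, and Kerr is a critical point of $\mathcal H$ and of $\mathcal S$ (cf. [B1], [B3]).

Let $Q(h,k)$ be the coefficient of $s^2$ in $\mathcal H$ along a curve $(g_s,K_s)$ with tangent $(h,k)$, where $N,X$ are those of Kerr. For a curve of vacuum data with fixed Bartnik data, it is the coefficient of $s^2$ in $16\pi E$. Let $Q(h^{(4)})$ be the corresponding coefficient for $\mathcal S$. If $(h,k)$ is admissible, the coefficients of $N$ and $X$ in \eqref{RT} are $O(s^2)$. Therefore
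\begin{equation}\label{split}
Q(h,k)=Q(h^{(4)})+\int_MN\,D(k-K_*')\qquad\text{for every }(v,Y)\in C^\infty_\delta .
\end{equation}

For a spacetime vector field $\Xi$ along $M$, let $\mathcal K\Xi$ be the deformation of $(g,K)$ obtained by moving the slice along $\Xi$. If $\Xi$ is extended time-independently and $h^{(4)}=L_\Xi g^{(4)}$, then $\mathcal K\Xi=(h,K_*')$. On a connected open set, the kernel of $\mathcal K$ consists of the Killing fields of Kerr (cf. [Mo]). These are spanned by $\partial_t$ and $\partial_\phi$, together with the other rotations if $a=0$. A nonzero one does not vanish identically on $\Sigma$, and it is bounded only if it is a multiple of $\partial_t$.

\subsection{The projection formalism}
We also write (cf. [G])
$$g^{(4)}=-f(dt+\theta)^2+f^{-1}\tg,\qquad f=N^2-|X|^2,$$
and define the boost angle $\eta$ on $\Sigma$ by $\tanh\eta=X^\perp/N$. It is shown in \S8.1 that
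\begin{equation}\label{KK}
\begin{split}
\mathcal S={}&16\pi E(\tg)+\int_M\Big[-R_{\tg}+\frac{|df|^2}{2f^2}-\frac{f^2}2|d\theta|^2\Big]dV_{\tg}+2\int_\Sigma H_{\tg}\,dA_{\tg}\\
&+2\int_\Sigma\big[X^T(\eta)-N\bar H+\bar\omega(X^T)-\bar PX^\perp\big]dA_\gamma .
\end{split}
\end{equation}
For any function $\chi$, put $\zeta=(1-f-i\chi)/(1+f+i\chi)$, so that $|\zeta|<1$. Then
\begin{equation}\label{dual}
\Big[\frac{|df|^2}{2f^2}-\frac{f^2}2|d\theta|^2\Big]dV
=\Big[\frac{2|d\zeta|^2}{(1-|\zeta|^2)^2}-\frac{|d\chi+f^2{*d\theta}|^2}{2f^2}\Big]dV+d\chi\wedge d\theta,
\end{equation}
where norms and the Hodge star refer to $\tg$. On the unit disc we shall use the 1-form
\begin{equation}\label{varpi}
\varpi=\frac{\operatorname{Im}(\bar\zeta\,d\zeta)}{1-|\zeta|^2}=-\frac{d\chi}{2f}+d\arg(1+f+i\chi).
\end{equation}

\subsection{The Kerr metric}
From now on we normalize $m=1$ and $0\le a\le1$. Put
$$y=a\cos\vt,\quad S=r^2+y^2,\quad \Delta=r^2-2r+a^2,\quad d\psi=d\phi-\frac{a\,dr}\Delta,\quad\alpha=a\sin^2\vt\,d\psi .$$
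Let $g_0$ and $d\sigma$ be the metric and area form of the unit sphere with coordinates $(\vt,\psi)$. Then $d\alpha=2y\,d\sigma$, and Kerr is given by
\begin{equation}\label{kerr}
\tg=(dr+\alpha)^2+w^2g_0,\qquad w^2=(r-1)^2+y^2-1,\qquad \zeta=\frac1{r-1+iy},
\end{equation}
with $f+i\chi=1-2/(r+iy)$ and $d\chi=-f^2{*d\theta}$. The $r$-lines are shear-free geodesics of $\tg$, and $\zeta$ is antiholomorphic on the planes orthogonal to them.

The tube $r=\text{const}$ carries the metric
\begin{equation}\label{tube}
-N^2dt^2+S\,d\vt^2+\Lambda(d\psi-\Omega\,dt)^2=-f(\alpha-dt)^2+2\alpha(\alpha-dt)+Sg_0,
\end{equation}
where
$$b^2=\frac{a^2\sin^2\vt}S,\quad\Gamma=1+(2-f)b^2,\quad\Lambda=S\Gamma\sin^2\vt,\quad N^2=\frac\Delta{S\Gamma},\quad\Omega=\frac{(1-f)a}{S\Gamma}.$$
On its section $t=0$ we have $dA_\gamma=S\sqrt\Gamma\,d\sigma$, $\bar P=0$, and, for any $X$,
\begin{equation}\label{kj}
\bar H\,dA_\gamma=\kappa N\,d\sigma,\qquad 2\bar\omega(X^T)\,dA_\gamma=-j\,\langle X,\partial_\psi\rangle\,d\sigma,
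\end{equation}
with $\kappa=\partial_r(S^2\Gamma)/(2S)=2r+(r+1)b^2$ and $j=-S\Gamma\,\partial_r\Omega=2\kappa\Omega-2a/S$.

\section{The auxiliary BVP}

In \S3--\S5 we take $M=\{r\ge r_1\}$ with $r_1>2$, and we assume that $h$ and $k$ vanish near $\Sigma$.

We shall bring the deformed quotient metric to the form
\begin{equation}\label{gauss}
\tg=(dr+\alpha)^2+w^2\hat g,\qquad \hat g=g_0(e^{2U}\cdot,\cdot),
\end{equation}
with the same $\alpha$ as for Kerr. Here $w$ is a function and $U$ is a symmetric trace-free endomorphism of $TS^2$, both depending on $r$. In an oriented orthonormal frame of $g_0$ we put $\mu=U_{11}+iU_{12}$. We also put
$$x=\Big(\frac{w^2}{1-|\zeta|^2}-y^2\Big)^{1/2},\qquad Z=x+iy .$$
For Kerr, $x=r-1$ and
\begin{equation}\label{BPS}
\mu=0,\qquad w_r=x/w,\qquad \zeta_r=-\zeta/Z .
\end{equation}

\begin{lemma}\label{gauge}
Let $h^{(4)}\in C^\infty_\delta$ and $\tau\in C^\infty(\Sigma)$. There is a unique vector field $\xi$ on $M$ such that
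$$(\tg'+L_\xi\tg)(\partial_r,\cdot)=0\ \text{ on }M,\qquad \xi=-\Omega\tau\,\partial_\psi\ \text{ on }\Sigma .$$
Moreover $\xi=V+O(r^{1-\delta})$, with derivatives, for a vector field $V$ on $S^2$.
\end{lemma}
\begin{proof}
Let $\xi^0=(dr+\alpha)(\xi)$, and let $\xi^S$ be the projection of $\xi$ to $S^2$. For $e$ orthogonal to $\partial_r$, the equations read
$$2\partial_r\xi^0=-\tg'(\partial_r,\partial_r),\qquad w^2g_0(\partial_r\xi^S,e)+d\alpha(\xi^S,e)=-e(\xi^0)-\tg'(\partial_r,e).$$
These are linear ODEs in $r$. They give $\xi^0=O(r^{1-\delta})$ and $\partial_r\xi^S=O(r^{-1-\delta})$.
\end{proof}

A dot will denote the variation in this gauge, that is, along $h^{(4)}+L_\xi g^{(4)}$. To first order the metric then has the form \eqref{gauss}, and
\begin{equation}\label{divV}
\dot w/w\to\tfrac12\dv_{g_0}V\qquad\text{as }r\to\infty .
\end{equation}

Set $\lambda=\frac25$ and $\varphi=f'|_\Sigma$. Given $(h,k)$, we look for $(v,Y)\in C^\infty_\delta$ and $\tau\in C^\infty(\Sigma)$ with $\int\tau\,d\sigma=0$ such that
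\begin{equation}\label{BVP}
\begin{cases}
\text{(a)}\quad d(f^2{*d\theta})'=0&\text{on }M,\\
\text{(b)}\quad \tr(k-K_*')=0&\text{on }M,\\
\text{(c)}\quad (w_r-x/w)^{\textstyle\cdot}=0&\text{on }M,\\
\text{(d)}\quad Y^T=\varphi\alpha-N^2d\tau-\Omega\Lambda\,\tau\,d\Omega,\quad Y^\perp=-\lambda N\tau&\text{on }\Sigma .
\end{cases}
\end{equation}
In (d) we regard $Y^T$ as a 1-form. By (a) there is a unique $\chi'\in C^\infty_\delta$ with $d\chi'=-(f^2{*d\theta})'$, and this defines $\dot\zeta$ in (c). By (b) the last term in \eqref{split} is $\int N|k-K_*'|^2$. Condition (c) is an ODE of the form
\begin{equation}\label{ode}
\dot w_r=O(r^{-3})\,\dot w+O(r^{-1})\,\dot\zeta .
\end{equation}
Hence $\dot w$ is bounded, and $\dv V=0$ by \eqref{divV}.

\begin{proposition}\label{pos}
For each $a\in[0,1]$ and each $r_1>2$ sufficiently close to $2$, there is $c>0$ such that \textup{(a), (c), (d)} imply
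$$Q(h^{(4)})\ge c\int_\Sigma\big(\varphi^2+|\nabla\tau|^2+\dot\chi^2\big)d\sigma+c\int_Mw^2\big(|\dot\mu_r|^2+|(\zeta_r+\zeta/Z)^{\textstyle\cdot}|^2\big)dr\,d\sigma .$$
\end{proposition}

\begin{proposition}\label{solve}
For such $r_1$, the BVP \eqref{BVP} has a unique solution for every $(h,k)\in C^\infty_\delta\times C^\infty_{\delta+1}$ vanishing near $\Sigma$.
\end{proposition}

These are proved in \S4 and \S5. We first note what happens near equality.

\begin{corollary}\label{equal}
Let $h^{(4)}_n$ satisfy \textup{(a), (c), (d)} and $Q(h_n^{(4)})\to0$. Then there are time-independent vector fields $\Xi_n$ with $h_n^{(4)}-L_{\Xi_n}g^{(4)}\to0$ in $L^2_{loc}$. If $h^{(4)}$ satisfies \textup{(a), (c), (d)} and $Q(h^{(4)})=0$, then $\tau=0$ and $h^{(4)}=L_\Xi g^{(4)}$ with $\Xi|_\Sigma=0$.
\end{corollary}
\begin{proof}
The values of $\dot w,\dot\zeta,\dot\mu$ on $\Sigma$ are linear expressions in $\varphi,\tau,\dot\chi$ (cf. \eqref{q}). Together with (c), the bulk terms in Proposition \ref{pos} control a linear ODE system for $(\dot w,\dot\zeta,\dot\mu)$ along each ray. So these three tend to $0$ in $L^2_{loc}$. Then $d\dot\theta=-(f^{-2}{*d\chi})^{\textstyle\cdot}\to0$ in $H^{-1}_{loc}$. Since $M$ is simply connected, $\dot\theta_n-du_n\to0$ in $L^2_{loc}$ for suitable functions $u_n$. Take $\Xi_n=u_n\partial_t-\xi_n$. In the case of equality $\varphi=\tau=0$, so $\xi=0$ on $\Sigma$ and $\dot\theta$ pulls back to zero on $\Sigma$. Thus $u$ can be chosen to vanish there.
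\end{proof}

\section{Positivity of the action}

In this section we prove Proposition \ref{pos}.

\subsection{Two identities}
Let $\tg$ be any metric of the form \eqref{gauss}, and put $\ell=\partial_r$. Given a local oriented orthonormal frame $\hat e_1,\hat e_2$ of $g_0$, let $e_i\in\ell^\perp$ be the lift of $w^{-1}e^{-U}\hat e_i$. Let $A=\langle\nabla e_2,e_1\rangle$ and $A_0=\langle\nabla^{g_0}\hat e_2,\hat e_1\rangle$ be the connection forms. Then $dA_0=d\sigma$, and $A-A_0$ is globally defined.

\begin{lemma}\label{id1}
For any map $\zeta$ to the unit disc,
\begin{multline*}
\int_{r_1\le r\le R}\Big[-R_{\tg}+\frac{2|d\zeta|^2}{(1-|\zeta|^2)^2}\Big]dV
=\int_{r_1\le r\le R}(L_0+L_1+L_2)\,dr\,d\sigma\\
+\Big[\int_{S^2}4ww_r\,d\sigma-2(A-A_0+\varpi)\wedge\alpha\Big]^{r=R}_{r=r_1},
\end{multline*}
where
\begin{align*}
L_0&=-2w_r^2+\frac{2y^2}{w^2}-2+\frac{2w^2|\zeta_r|^2}{(1-|\zeta|^2)^2}-4y\,\varpi(\ell),\\
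L_1&=2w^2|\mu_r|^2+4y\operatorname{Im}(\bar\mu\mu_r)+O(w^2|\mu|^2|\mu_r|^2+|\mu|^3|\mu_r|),\\
L_2&=\frac{2w^2|e_1(\zeta)-ie_2(\zeta)|^2}{(1-|\zeta|^2)^2}.
\end{align*}
\end{lemma}
\begin{proof}
The unit field $\ell$ is geodesic, with $\dv\ell=2w_r/w$ and twist $y/w^2$. Let $J$ be the determinant of $\nabla\ell$ on $\ell^\perp$. Up to terms of fourth order in $\mu$,
$$J=\frac{w_r^2}{w^2}+\frac{y^2}{w^4}-|\mu_r|^2,\qquad A(\ell)=-\frac y{w^2}-\operatorname{Im}(\bar\mu\mu_r).$$
The second formula follows from $\nabla_\ell e_i=[\ell,e_i]+\nabla_{e_i}\ell$ and the expansion $e^U\partial_re^{-U}=-U_r-\frac12[U,U_r]+\cdots$. The Raychaudhuri equation and the Gauss equation for the bundle $\ell^\perp$ give
$$Ric(\ell,\ell)=2J-\dv\big((\dv\ell)\ell\big),\qquad \sec(\ell^\perp)=dA(e_1,e_2)-J .$$
Also
$$\frac{2|d\zeta|^2}{(1-|\zeta|^2)^2}=\frac{2|\zeta_r|^2}{(1-|\zeta|^2)^2}+\frac{L_2}{w^2}-2\,d\varpi(e_1,e_2).$$
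Since $R_{\tg}=2Ric(\ell,\ell)+2\sec(\ell^\perp)$, the 2-forms in the integrand combine to
$$-2\,d\sigma\wedge dr-2\,d(A-A_0+\varpi)\wedge(dr+\alpha).$$
Integrate the last term by parts and use $d\alpha=2y\,d\sigma$.
\end{proof}

\begin{lemma}\label{id2}
Let $W=4(x+y\arg Z)$. Then
$$L_0=-\partial_rW-2\Big(w_r-\frac xw\Big)^2+\frac{2w^2}{(1-|\zeta|^2)^2}\Big|\zeta_r+\frac\zeta Z\Big|^2 .$$
\end{lemma}
\begin{proof}
We have $|Z|^2=w^2/(1-|\zeta|^2)$, and
$$\partial_rW=4x\,\partial_r\log|Z|=4x\Big(\frac{w_r}w+\frac{\operatorname{Re}(\bar\zeta\zeta_r)}{1-|\zeta|^2}\Big).$$
Expanding the two squares gives the formula.
\end{proof}

Both squares in Lemma \ref{id2} vanish at Kerr by \eqref{BPS}, and so does $L_2$. Condition (c) removes the only negative square. The term $L_1$ is handled by the next lemma.

\begin{lemma}\label{shear}
Let $w$ be as in \eqref{kerr}. There is $c>0$ such that along each ray
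$$\int_{r_1}^\infty\big(2w^2|\mu_r|^2+4y\operatorname{Im}(\bar\mu\mu_r)\big)dr\ge c\int_{r_1}^\infty w^2|\mu_r|^2dr-4|y||\mu(r_1)|^2 .$$
\end{lemma}
\begin{proof}
Assume $y\ne0$. Since $|y|\le1$, we have $w^2\ge(r-2+|y|)^2$. So the variable $T=\int_{r_1}^r|y|w^{-2}dr$ ranges over an interval of length at most $1$. With $\tilde\mu=e^{iT\operatorname{sgn}y}\mu$, the left side equals $2|y|\int(|\tilde\mu_T|^2-|\tilde\mu|^2)dT$. On such an interval, for $\varkappa=1.1$,
$$\int|\tilde\mu_T|^2\ge\varkappa^2\int|\tilde\mu|^2-\varkappa\tan\varkappa\,|\tilde\mu(0)|^2 .$$
The lemma follows because $\varkappa>1$ and $\tan\varkappa/\varkappa<2$.
\end{proof}

\subsection{The curve of metrics}
Kerr is a critical point of $\mathcal S$, so $Q(h^{(4)})$ may be computed along any curve with tangent $h^{(4)}$ and fixed $\gamma$. By diffeomorphism invariance, we may also add $L_\Xi g^{(4)}$ to $h^{(4)}$ if $\Xi\in C^\infty_{\delta-1}$ is tangent to $M$ and vanishes on $\Sigma$.

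On $\Sigma$ let $\iota_s(\vt,\psi)=(\vt,\psi+s\Omega\tau)$, and put
\begin{equation}\label{curve}
\alpha_s=\iota_s^*\alpha,\quad p_s=\alpha_s-s\,d\tau,\quad f_s=f+s\varphi,\quad X_s^T=f_sp_s-\alpha_s .
\end{equation}
By (d), $X_s^T$ has derivative $Y^T$ at $s=0$, and $\eta_s=-s\lambda\tau+O(s^2)$. As $\gamma$ is fixed, the pullbacks of $\tg_s$ and $\theta_s$ to $\Sigma$ are
\begin{equation}\label{pull}
\alpha_s^2+f_sq_s\quad\text{and}\quad \frac{\alpha_s}{f_s}-p_s,\qquad\text{where } q_s=\gamma+f_sp_s^2-2p_s\alpha_s .
\end{equation}
We use $\iota_s$ as the coordinate on $\Sigma$, so that $\alpha_s$ becomes $\alpha$.

In the interior choose $\tg_s$ of the form \eqref{gauss}, and choose $f_s,\chi_s,\theta_s$. We require the boundary values above, and first derivatives equal to the dotted variations of \S3. Let $n_s$ be the flow of $V$, which preserves $d\sigma$. For large $r$ we take $w_s=w+s\dot w$. There we take $\hat g_s,f_s,\chi_s,\theta_s$ to be the pullbacks by $n_s$ of fields that tend to $g_0,1,0,0$ at the rate $r^{-\delta}$. Undoing $\iota_s$ near $\Sigma$ and $n_s$ near infinity gives an asymptotically flat curve. By Lemma \ref{gauge}, its tangent differs from $h^{(4)}$ by a term $L_\Xi g^{(4)}$ as above.

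We insert \eqref{dual} and Lemmas \ref{id1} and \ref{id2} into \eqref{KK}. By (a) and (c), the two negative squares are $O(s^4)$. It remains to collect the terms at infinity and on $\Sigma$.

\subsection{The terms at infinity}
Since $\hat g_s$ has area form $d\sigma$ and $w_s=r+O(1)$, the ADM flux of $\tg_s$ through $\{r=R\}$ is
$$\int\Big(\frac{2w^2}R+2R-4ww_r\Big)d\sigma+O(R^{1-2\delta}).$$
Adding $\int(4ww_r-W)d\sigma$ gives $\int\big(2(w-R)^2/R+4(w-x)\big)d\sigma+o(1)$, which tends to zero. The terms $\varpi\wedge\alpha$ and $d\chi\wedge\theta$ also tend to zero. We are left with $-2I(s)$, where
$$I(s)=\int_{S^2}(A_s-A_0)\wedge\alpha$$
and $A_s$ is the connection form of $n_s^*g_0$ in the frame $e^{-U}\hat e_i$.

We claim that $I(s)=O(s^3)$. The derivative of $A_s$ is $\pm\frac12*\dv\,\partial_s(n_s^*g_0)$, computed in the metric $n_s^*g_0$, plus the differential of the rate of rotation of the frame. That rate is $O(|[U,\partial_sU]|)=O(s^2)$. Hence
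$$\frac{dI}{ds}=\pm\frac12\int\langle\dv L_Vg_0,(n_s)_*\alpha\rangle\,d\sigma+O(s^2).$$
This vanishes at $s=0$, because $\alpha$ is dual to a Killing field of $g_0$. Write $V=*d\upsilon$, so that $\dv L_Vg_0=*d(\Delta_0+2)\upsilon$ with $\Delta_0=\dv\nabla$. Since $dL_V\alpha=2V(y)\,d\sigma=\pm2a\upsilon_\psi\,d\sigma$, the second derivative of $I$ at $0$ is a multiple of $\int\upsilon_\psi(\Delta_0+2)\upsilon\,d\sigma=0$. This proves the claim.

\subsection{The terms on $\Sigma$}
We drop the index $s$. Since $dp=d\alpha=2y\,d\sigma$, formulas \eqref{varpi} and \eqref{pull} give
\begin{equation}\label{chi}
\int_\Sigma d\chi\wedge\theta+2\varpi\wedge\alpha=\int_\Sigma\big(2y\chi-4y\arg(1+f+i\chi)\big)d\sigma .
\end{equation}
Define $\rho>0$ by $dA_q=(\rho^2+y^2)d\sigma$, and put $\tilde Z=\frac12(1+f+i\chi)(\rho+iy)$. As $w^2=f(\rho^2+y^2)$ on $\Sigma$, we have $|\tilde Z|=|Z|$, and $\tilde Z=Z$ at $s=0$. The function $t\mapsto|Z|\cos t+yt$ has a maximum at $t=\arg Z$, with second derivative $-x$. Therefore
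\begin{equation}\label{excess}
W+2y\chi-4y\arg(1+f+i\chi)=G+2x(\arg\tilde Z-\arg Z)^2+O(s^3),
\end{equation}
where
$$G=2(1+f)\rho+4y\arctan(y/\rho).$$
The function $\chi$ has dropped out of $G$. This is the reason for the choice \eqref{curve}.

Next put
$$\mathcal C=2\int_\Sigma H_{\tg}\,dA_{\tg}-\int_\Sigma4ww_r\,d\sigma+2\int_\Sigma(A-A_0)\wedge\alpha .$$
We show in \S8.2 that $\mathcal C$ depends only on $f$ and $q$. Thus
$$\mathcal B=\int_\Sigma G\,d\sigma+\mathcal C+2\int_\Sigma\big[X^T(\eta)-N\bar H+\bar\omega(X^T)\big]dA_\gamma$$
is, to second order, a function of $s\varphi$ and $s\tau$ alone. Let $\mathcal B_2(\varphi,\tau)$ be its coefficient of $s^2$. The following lemma is proved in \S8.3 and \S8.4.

\begin{lemma}\label{bdry}
For each $a\in[0,1]$ and each $r_1>2$ sufficiently close to $2$, there is $c>0$ such that, whenever $\int\tau\,d\sigma=0$,
$$\mathcal B_2(\varphi,\tau)-4\int_\Sigma|y||\dot\mu|^2d\sigma\ge c\int_\Sigma(\varphi^2+|\nabla\tau|^2)\,d\sigma .$$
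\end{lemma}

We have now shown that $Q(h^{(4)})$ is the sum of $\mathcal B_2$, the integral of $L_1$ to second order, and the nonnegative contributions of $L_2$ and of the positive squares in Lemma \ref{id2} and \eqref{excess}. The variation of $\arg\tilde Z-\arg Z$ is $r_1\dot\chi/(2x)$ plus a multiple of $\varphi$. So Lemmas \ref{shear} and \ref{bdry} give Proposition \ref{pos}.\qed

\section{Ellipticity and solvability of BVP \eqref{BVP}}

In this section we prove Proposition \ref{solve}. We first rewrite \eqref{BVP} as a determined system.

For general $h^{(4)}$, define $\chi'\in C_\delta^{l,\epsilon}$ by requiring $d\chi'+(f^2{*d\theta})'$ to be divergence free and tangent to $\Sigma$. When (a) holds, this agrees with the earlier definition. Let $\hat w$ be the solution of the ODE \eqref{ode} with $\hat w=\dot w$ on $\Sigma$. It is bounded, and (c) says that $z=\dot w-\hat w$ vanishes. Put
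$$\mathcal E_1=*d(f^2{*d\theta})',\qquad \mathcal E_2=\tr(k-K_*'),\qquad \mathcal E_3=\frac1w\Big(z_{rr}+\frac{3y^2+1}{w^4}z\Big).$$
The Raychaudhuri equation is $w_{rr}=y^2w^{-3}-\frac12w\,Ric(\ell,\ell)+O(w|\mu_r|^2)$, and $Ric(\ell,\ell)=2w^{-4}$ for Kerr. Linearizing it, we find
$$\mathcal E_3=-\tfrac12Ric_{\tg}'(\ell,\ell)+\cdots .$$
The omitted terms come from $\hat w$ and from $(L_\xi Ric)(\ell,\ell)$. They involve at most one derivative of $h^{(4)}$, possibly integrated along rays, and they are $O(r^{-3})$. So they are compact operators from $C^{l,\epsilon}_\delta$ to $C^{l-2,\epsilon}_{\delta+2}$. Likewise, up to compact terms, $z_r|_\Sigma$ equals $\dot w_r|_\Sigma$, which is a differential expression of order one in $h^{(4)}$ and of order two in $\tau$.

Extend $\tau$ to $M$ as a decaying harmonic function, and consider
\begin{equation}\label{BVP2}
\begin{cases}\mathcal E_1+d\mathcal E_2=0,\quad \mathcal E_3=0,\quad\Delta_{\tg}\tau=0&\text{on }M,\\
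\mathcal E_2=0,\quad z_r=0,\quad \text{(d)}&\text{on }\Sigma .\end{cases}
\end{equation}
Since $\mathcal E_1$ is divergence free, $\mathcal E_2$ is harmonic and hence zero. So \eqref{BVP2} is equivalent to \eqref{BVP}. It has five equations and five boundary conditions. Let $\mathcal A$ be its linear part in $(v,Y,\tau)$, acting on $(v,Y)\in C^{l,\epsilon}_\delta$ and $\tau\in C^{l+1,\epsilon}_\delta$ with $\int_\Sigma\tau\,d\sigma=0$. We verify the conditions of [ADN] for all $a\in[0,1]$.

\subsection{Ellipticity in the interior}
Freeze the coefficients, and let $(v,Y)$ be a plane wave solution with real frequency $\varsigma\ne0$. Then $\mathcal E_1=\mathcal E_2=0$, so $\theta'$ is exact.

Let $\mathbf n=\partial_t-X$. For constant coefficients, $L_{u\mathbf n}g^{(4)}$ has $h=0$, $f'=0$, $\theta'=N^2f^{-1}du$ and $Y=-N^2\nabla u$. It does not change $Ric_{\tg}$. Subtracting such a deformation, we get $\theta'=0$ and $\tg'=f'C$, where $C=g+2f\theta^2$ is positive definite. Write $\varsigma=\varsigma_0\ell+\varsigma_\perp$. The symbol of $2Ric'(\ell,\ell)$ on $\tg'=f'C$ is
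$$C(\ell,\ell)|\varsigma_\perp|^2-2\varsigma_0\,C(\ell,\varsigma_\perp)+\varsigma_0^2\tr_{\ell^\perp}C>0 .$$
So $f'=0$, and the original solution is $L_{u\mathbf n}g^{(4)}$. Now $\mathcal E_2=0$ gives $\Delta_gu=0$, so $u=0$. In dimension three, ellipticity implies proper ellipticity.

\subsection{Complementing boundary condition}
Freezing the coefficients at a point of $\Sigma$ gives a half space in Minkowski spacetime, with $N,X,\alpha,\Omega$ constant and $\lambda=0$. Let $(v,Y,\tau)$ be the real part of an exponentially decaying solution with nonzero tangential frequency. We pass to a quotient whose boundary is a flat torus. Then (a), (b), (d) hold and $\dot w_r=0$. The last condition makes $\lim_{r\to\infty}\xi^0$ harmonic on the torus, and therefore zero. So $\xi$ converges to a vector field $V$ on the torus.

We compute $Q(h^{(4)})$ as in \S4, with $g_0$ flat, $y=0$, and the term $-2$ omitted from $L_0$. Lemma \ref{id2} is not needed, and for large $r$ we let $w_s^2\hat g_s$ converge to the pullback of the flat metric by $n_s$. At infinity $A-A_0$ is then exact and contributes nothing. On $\Sigma$ the left side of \eqref{chi} vanishes, because $d\alpha=dp=0$. The second variation of $\mathcal C$ is the integral of a tangential derivative (cf. \S8.3), and $\bar H=\bar\omega=0$. Hence
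$$Q(h^{(4)})\ge\int\frac{2w^2|\dot\zeta_r|^2}{(1-|\zeta|^2)^2}\,dr\,d\sigma .$$
On the other hand, \eqref{split} with $(h,k)=0$ gives $Q(h^{(4)})=-\int N|K_*'|^2$. So $L_Yg=0$ and $\dot\zeta_r=0$. By decay, $Y=0$ and $f'=0$. It follows that $v=0$, and $\tau=0$ by (d).

\subsection{The index}
As $r\to\infty$, the operator $\mathcal A$ tends to a constant coefficient elliptic operator on $(Y,\tau)$, together with the operator
\begin{equation}\label{cone}
2v_{rr}+\frac2rv_r+\frac1{r^2}\Delta_0v .
\end{equation}
The indicial roots are integers or $\pm\sqrt{n(n+1)/2}$, $n\ge0$. None of them equals $-\delta$. Hence $\mathcal A$ is Fredholm (cf. [LM]), and its index does not depend on $a$.

For $a=0$ the system decouples up to compact terms. The problem for $v$ deforms to the Neumann problem for \eqref{cone}. By separation of variables this has index $-1$, since there is no decaying solution for $n=0$. In the problem for $(Y,\tau)$ we drop the compact term $\lambda N\tau$ and solve successively:
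\begin{enumerate}
\item a Dirichlet problem for $\mathcal E_2$, which is solvable in $C_{\delta+1}$ under one linear condition;
\item a Neumann problem for $\chi'$, which determines $d\theta'$;
\item a Neumann problem for the exact part of $\theta'$.
\end{enumerate}
Then (d) determines $\tau$. The solution is unique, so this index is also $-1$. Thus $\operatorname{ind}\mathcal A=-2$.

\subsection{Kernel and range}
An element of the kernel is smooth, and it solves \eqref{BVP} with $(h,k)=0$. By \eqref{split} and Proposition \ref{pos}, $Q(h^{(4)})=0$ and $K_*'=0$. Corollary \ref{equal} gives $\tau=0$ and $h^{(4)}=L_\Xi g^{(4)}$ with $\Xi|_\Sigma=0$. Since $\mathcal K\Xi=(h,K_*')=0$, we get $\Xi=0$. So $\mathcal A$ is injective, and its range has codimension two.

There are two independent linear functionals on the target space which vanish on the left side of \eqref{BVP2}, for all $(h,k,v,Y,\tau)$. For the first, recover $\mathcal E_2\in C_\delta$ from $\dv(\mathcal E_1+d\mathcal E_2)$ and $\mathcal E_2|_\Sigma$, and take its coefficient of $1/r$. This is zero, because $\mathcal E_2\in C_{\delta+1}$. For the second, recover $z$ from $\mathcal E_3$, $z_r|_\Sigma$ and $z|_\Sigma=0$, and take $\lim_{r\to\infty}\int r^{-1}z\,d\sigma$. This equals $\frac12\int\dv V\,d\sigma=0$ by \eqref{divV}.

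The range of $\mathcal A$ is therefore the common kernel of these two functionals, and it contains the source produced by $(h,k)$. By uniqueness the solution does not depend on $l$, so it is smooth. This proves Proposition \ref{solve}.\qed

\section{General boundaries}

We now prove Theorem \ref{main}. Choose $r_1$ as in Proposition \ref{pos}, with $r_1<\min_\Sigma r$, and let $M_1=\{r\ge r_1\}$. Let $\Phi'$ be the linearized constraint operator.

Let $\mathbf u=(h,k)$ be admissible on $M$. After adding $\mathcal K\Xi$ for a compactly supported $\Xi$ that is tangent to $M$ and zero on $\Sigma$, we may assume that all components of $h$ vanish on $\Sigma$. This does not change $Q$. Extend $\mathbf u$ by zero to $M_1$. The extension is locally in $H^1\times L^2$. It solves $\Phi'\mathbf u=0$ in the sense of distributions, since the terms supported on $\Sigma$ are the variations of $H$, $P$ and $\omega$. When $h$ vanishes on the boundary, $Q$ is the integral of a quadratic expression in $h,\nabla h,k$, with no boundary terms. So $Q(\mathbf u)$ is the same on $M$ and on $M_1$.

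\begin{lemma}
There are smooth solutions $\mathbf u_n$ of $\Phi'\mathbf u_n=0$ on $M_1$ such that $\mathbf u_n-\mathbf u$ is supported in a fixed compact subset of the interior and tends to zero in $H^1\times L^2$.
\end{lemma}
\begin{proof}
Mollify $\mathbf u$ near $\Sigma$ to get $\tilde{\mathbf u}_n$, so that $\Phi'\tilde{\mathbf u}_n\to0$ in $H^{-1}$. The operator $\Phi'$ has surjective symbol. Hence it has a right parametrix $\mathcal P:H^{-1}\to H^1\times L^2$ with kernel supported near the diagonal. The errors $\Phi'(\tilde{\mathbf u}_n-\mathcal P\Phi'\tilde{\mathbf u}_n)$ tend to zero in $C^\infty$ and have support in a fixed compact set. They are images under $\Phi'$ of compactly supported tensors, so they are orthogonal to the kernel of the adjoint of $\Phi'$.

We now use the following result of [CS], [CD]. On a smooth bounded domain, a smooth compactly supported source orthogonal to this kernel is the image under $\Phi'$ of a smooth tensor that vanishes to infinite order at the boundary and depends continuously on the source. Applying it removes the errors.
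\end{proof}

Solve \eqref{BVP} for $\mathbf u_n=(h_n,k_n)$. By \eqref{split} and Proposition \ref{pos},
$$Q(\mathbf u)=\lim Q(\mathbf u_n)=\lim\Big(Q(h_n^{(4)})+\int N|k_n-K_*'|^2\Big)\ge0 .$$

Suppose that $Q(\mathbf u)=0$. Then both terms tend to zero. By Corollary \ref{equal}, $\mathcal K\Xi_n\to\mathbf u$ in $L^2_{loc}\times H^{-1}_{loc}$. The leading terms of $\mathcal K$ are the Killing operator on the tangential part of $\Xi$ and the Hessian on its normal part. So on bounded domains the inequalities of Korn and Ne\v cas give
$$\|\Xi\|_{H^1}\le C\big(\|\mathcal K\Xi\|_{L^2\times H^{-1}}+\|\Xi\|_{L^2}\big).$$
After subtracting Killing fields, $\Xi_n$ therefore converges to some $\Xi$ with $\mathcal K\Xi=\mathbf u$.

On the connected region $M_1\setminus M$ we have $\mathcal K\Xi=0$. Subtracting one more Killing field, we may assume $\Xi=0$ there. All second derivatives of $\Xi$ are linear combinations of $\Xi,\nabla\Xi,h,\nabla h,k$. Hence $\Xi\in H^2_{loc}$, and $\Xi$ is smooth on $M$ up to the boundary. It follows that $\Xi$ and its first derivatives vanish on $\Sigma$. This completes the proof of Theorem \ref{main}.\qed

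\section{Local existence and uniqueness}

In this section we prove Theorem \ref{exist}. Let $\beta$ be the Bianchi operator of Kerr, and put $\delta^*\Xi=\frac12L_\Xi g^{(4)}$. Following [An], we add an unknown boost angle $F$ on $\Sigma$ and set
$$\Pi(g^{(4)},F)=(\gamma,\ H\cosh F+P\sinh F,\ P\cosh F+H\sinh F,\ \omega+dF).$$
These are the Bartnik data of a slice through $\Sigma$ which has been boosted by $F$. Put
$$\mathcal U=C^{l,\epsilon}_\delta\times C^{l,\epsilon}(\Sigma),\qquad\mathcal L(h^{(4)},F)=\big(Ric'+\delta^*\beta h^{(4)},\ \Pi',\ \beta h^{(4)}|_\Sigma\big).$$
We use two facts from [An]. The operator $\mathcal L$ is elliptic at every stationary vacuum metric (Theorem 4.1 there), and it has index zero on the exterior of the unit ball in Minkowski spacetime (Lemmas 6.2 and 6.3 there). Deforming $\Sigma$ to a coordinate sphere and then letting $(m,a)\to0$, we conclude that $\mathcal L$ has index zero at Kerr.

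Let $\Xi_1,\Xi_2,\Xi_3$ be the Euclidean rotations, cut off near $\Sigma$. Let $\mathcal X$ be the space of time-independent vector fields in $C^{l+1,\epsilon}_{\delta-1}+\operatorname{span}\{\Xi_i\}$ that vanish on $\Sigma$. Define $d_0:\mathcal X\to\mathcal U$ by $d_0\Xi=(L_\Xi g^{(4)},F_\Xi)$, where $F_\Xi$ undoes the boost of the slice. Then $d_0$ is injective, and its image is annihilated by $d_1=(Ric',\Pi')$.

\begin{proposition}\label{ker}
Every smooth element of $\ker d_1$ with $h^{(4)}\in C^\infty_\delta$ lies in $d_0\mathcal X$.
\end{proposition}
\begin{proof}
Subtracting $d_0(u\partial_t)$ for a suitable function $u$, we may assume $F=0$. Then $(h,K_*')$ is admissible. The first variation of $\mathcal S$ is a sum of terms linear in the Einstein tensor and in $(H-\bar H,P-\bar P,\omega-\bar\omega)$. Differentiating it along $h^{(4)}$ gives $Q(h^{(4)})=0$. By \eqref{split} and \S6, $(h,K_*')=\mathcal K\Xi$, where $\Xi|_\Sigma=0$ and $F_\Xi=0$. Integrating the equations for $\nabla^2\Xi$ along rays gives $\Xi=O(r)$ and $\nabla\Xi=O(1)$.

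Now $h^{(4)}-L_\Xi g^{(4)}=(0,v,Y)$ is a linearized vacuum solution that leaves $g$ and $K$ unchanged. So $(v,Y)$ is the lapse and shift of a Killing field. It is bounded and $v\to0$, so it is zero. Finally, the decay of $L_\Xi g^{(4)}=h^{(4)}$ implies that $\Xi$ is a rotation up to $O(r^{1-\delta})$.
\end{proof}

Every stationary asymptotically flat metric satisfies the Bianchi identity. Its Einstein tensor $\mathbf G$ also satisfies
$$\int_M\langle\mathbf G,L_{\Xi_i}g^{(4)}\rangle\,N\,dV_g=0 .$$
Indeed, this integral is a flux at infinity. The linear part of $\mathbf G$ has no flux against a Euclidean Killing field, and the remainder contributes $O(r^{1-2\delta})$. We write these identities together as $d_2^{\,g}Ric_{g^{(4)}}=0$. Here $d_2^{\,g}:C^{l-2,\epsilon}_{\delta+2}\to C^{l-3,\epsilon}_{\delta+3}\oplus\mathbb R^3$ is linear and depends continuously on the metric. We denote its value at Kerr by $d_2$.

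The operator $\beta\delta^*$ is of Laplace type on four components. With Dirichlet conditions, its index is $4$ in the weight $\delta-1$ and $-4$ in the weight $\delta+1$. Thus $\beta d_0$ has index $7$, and $d_2\delta^*$ with Dirichlet conditions has index $-7$.

The map $d_2$ is onto. To see this, note that a functional annihilating its range is given by constants $c_i$ and a smooth field $\Xi=o(r)$ vanishing on $\Sigma$, such that $\Xi+\sum c_i\Xi_i$ is Killing. Then $\Xi+\sum c_i\Xi_i=0$, so $c_i=0$ and $\Xi=0$. Consequently $C^{l-2,\epsilon}_{\delta+2}=\ker d_2\oplus\mathcal W$ for a closed subspace $\mathcal W$. Let $\pi$ be the projection onto $\ker d_2$.

Since $\beta d_0$ is Fredholm, $\mathcal U=\mathcal U_0\oplus d_0\mathcal X$. Here $\mathcal U_0$ is defined by finitely many linear conditions on $h^{(4)}$, and by requiring $\beta h^{(4)}$ to lie in a finite dimensional space of smooth compactly supported fields. Up to finite rank, $\mathcal L$ is block triangular in these splittings. One diagonal block is
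\begin{equation}\label{d1}
d_1:\mathcal U_0\to\ker d_2\times T\mathbf B ,
\end{equation}
and the other has index $7-7=0$. So \eqref{d1} has index zero. Its kernel is smooth by the ellipticity of $\mathcal L$, and hence trivial by Proposition \ref{ker}. Thus \eqref{d1} is an isomorphism.

By the inverse function theorem, $(g^{(4)},F)\mapsto(\pi Ric_{g^{(4)}},\Pi)$ is a local diffeomorphism on the affine space through Kerr parallel to $\mathcal U_0$. If $\pi Ric_{g^{(4)}}=0$, then $Ric_{g^{(4)}}\in\mathcal W$. Near Kerr, $d_2^{\,g}$ is injective on $\mathcal W$, so $Ric_{g^{(4)}}=0$. A change of time $t\mapsto t+u$, with $u|_\Sigma=0$ and $\nu(u)$ determined by $F$, then produces a slice with the prescribed data. This proves existence.

For uniqueness, let a stationary vacuum metric be close to Kerr in $C^{l+2,\epsilon}_\delta$. Since $\mathcal U=\mathcal U_0\oplus d_0\mathcal X$, the implicit function theorem gives a diffeomorphism, generated by an element of $\mathcal X$, which moves it into the affine space above. There it coincides with the solution just constructed.\qed

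\section{Appendix}

\subsection{The action in the projection formalism}
We prove \eqref{KK}. The two standard decompositions of the scalar curvature $R^{(4)}$ are
\begin{align*}
R^{(4)}N\,dV_g&=\big[N(R_g+D(K_*))-2\dv(\nabla N+(\tr K_*)X)\big]dV_g\\
&=\Big[R_{\tg}+\dv\nabla\log f-\frac{|df|^2}{2f^2}+\frac{f^2}2|d\theta|^2\Big]dV_{\tg}.
\end{align*}
At infinity, the two divergence terms change $E(g)$ into $E(\tg)$.

The tube $\mathbb R\times\Sigma$ has lapse $N/\cosh\eta$. Its unit normal is obtained from $\nu$ by a boost of angle $\eta$. Let $\mathsf H$ be its mean curvature, and let $\tilde\nu$ be the $\tg$-unit normal of $\Sigma$. Computing $\mathsf H$ in the two formalisms gives
\begin{align*}
\frac{N\mathsf H}{\cosh\eta}\,dA_\gamma&=\big[NH+\nu(N)+X^\perp\tr K_*-X^T(\eta)\big]dA_\gamma\\
&=\big[H_{\tg}-\tfrac12\tilde\nu(\log f)\big]dA_{\tg}.
\end{align*}
Substituting these formulas in the definition of $\mathcal S$ gives \eqref{KK}.

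\subsection{The boundary term $\mathcal C$}
Away from the zeros of $\alpha$, write $\ell=\cos\varrho\,\tilde\nu+\sin\varrho\,e$ on $\Sigma$, where $e$ is a unit tangent vector. Then $\tan\varrho=|\alpha|_q/\sqrt f$. Let $e^\perp$ be the rotation of $e$, and let $II$ be the second fundamental form of $\Sigma$ in $\tg$. Since $\ell$ is geodesic,
$$H_{\tg}-\cos\varrho\,\dv\ell=\sin^2\varrho\,II(e^\perp,e^\perp)-\sin\varrho\cos\varrho\,\dv_\Sigma e-e(\varrho).$$
In the frame $e_1=\cos\varrho\,e-\sin\varrho\,\tilde\nu$, $e_2=e^\perp$,
$$A\wedge\alpha=\big[\sin\varrho\cos\varrho\,\dv_\Sigma e-\sin^2\varrho\,II(e^\perp,e^\perp)\big]dA_{\tg}.$$
Also $4ww_r\,d\sigma=2\cos\varrho\,\dv\ell\;dA_{\tg}$. So $\mathcal C=-2\int e(\varrho)\,dA_{\tg}-2\int A_0\wedge\alpha$.

Here $A_0$ refers to the $g_0$-frame whose first vector is along $e^{-U}\partial_\psi$. Let $\Theta$ be the oriented angle from $\partial_\psi$ to this vector. Then $A_0\wedge\alpha=-d\Theta\wedge\alpha$, and therefore
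\begin{equation}\label{C}
\mathcal C=\int_\Sigma d\Psi\wedge *_q\alpha-4\int_\Sigma y\,\Theta\,d\sigma,\qquad \Psi=\log\Big(1+\frac f{|\alpha|_q^2}\Big).
\end{equation}

\subsection{Expansion of $\mathcal B$}
We write $r$ for $r_1$, and $\nabla$ for the gradient of $g_0$. Consider the surface $t=s\tau$ in the tube \eqref{tube}, parametrized by $\iota_s$. Comparing its metric with $\gamma$, we obtain, in the coordinate $\iota_s$,
\begin{equation}\label{q}
\begin{gathered}
q_s=Sg_0+s\big(\varphi\alpha^2-2\Lambda\tau\,d\Omega\,d\psi\big)+s^2q^{(2)}+O(s^3),\\
q^{(2)}=N^2d\tau^2-2\varphi\,\alpha\,d\tau+2\Lambda\Omega\tau\,d\Omega\,d\tau+\Lambda\tau^2d\Omega^2 .
\end{gathered}
\end{equation}
In the orthonormal frame of $Sg_0$ along $\partial_\vt,\partial_\psi$, the first order term is
$$\begin{pmatrix}0&u\\u&b^2\varphi\end{pmatrix},\qquad u=-\Gamma\sin\vt\,\Omega_\vt\,\tau .$$
In particular $4|\dot\mu|^2=\frac14b^4\varphi^2+u^2$ on $\Sigma$. We list the coefficients of $s^2$ in the terms of $\mathcal B$, as densities with respect to $d\sigma$.

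\smallskip
1. \emph{The term $G$.} We have $G_\rho=4r(r-1)/S$ and $G_{\rho\rho}=8ry^2/S^2$. The first order term is $(2r+(r-1)b^2)\varphi$, and the Jacobian of $\iota_s$ is $1+s\Omega\tau_\psi$. This gives
$$g_2\varphi^2+\Omega\big(2r+(r-1)b^2\big)\varphi\tau_\psi+(r-1)\big(\tr_{Sg_0}q^{(2)}-u^2\big),$$
where
$$g_2=\frac{Sb^2}{2r}-\frac{(r-1)b^4}4-\frac{(r-1)Sb^4}{8r^2}+\frac{y^2b^4}{4r}.$$

2. \emph{The term $\mathcal C$.} At $s=0$ we have $\Psi=\log(\Delta/a^2\sin^2\vt)$, so $\Psi_\vt=-2\cot\vt$. The first variation of \eqref{C} vanishes for all variations of $f$ and $q$: the two integrals cancel in the off-diagonal entry, and the other entries give $\psi$-derivatives. So $q^{(2)}$ does not contribute. For the first order term in \eqref{q} we have
$$\dot\Psi=\frac{S(1+fb^2)}\Delta\,\varphi,\qquad \Theta=\frac s2u-\frac{s^2}8b^2\varphi u+\cdots .$$
Up to $\psi$-derivatives, and after an integration by parts in $\vt$, we obtain
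$$\mathcal C_2=\frac{\dot\Psi}{\sin\vt}\,\partial_\vt(a\sin^2\vt\,u)-\frac12yb^2\varphi u .$$
If $a=0$, then $\mathcal C=0$.

\smallskip
3. \emph{The remaining terms.} In the original coordinate, \eqref{curve} gives
$$X_s^T=-\Omega\Lambda\,d\psi+sY^T+s^2\varphi\big[(a\Omega\sin^2\vt-1)\,d\tau+a\sin^2\vt\,\tau\,d\Omega\big].$$
The lapse is $(f_s+|X_s^T|^2_\gamma)^{1/2}\cosh\eta_s$. By \eqref{kj}, the term $-2N\bar H$ contributes
$$\kappa\Big[\frac{\Gamma-4b^2}{4\Gamma N^2}\varphi^2+\Big(\frac{2aN^2}{S\Gamma}-\Omega\Big)\varphi\tau_\psi+\Omega^2N^2\tau_\psi^2-|N^2d\tau+\Omega\Lambda\tau\,d\Omega|^2_\gamma-\lambda^2N^2\tau^2\Big].$$
The terms $2\bar\omega(X^T)$ and $2X^T(\eta)$ contribute
$$j(1-a\Omega\sin^2\vt)\,\varphi\tau_\psi-2\lambda S\sqrt\Gamma\,\langle Y^T,d\tau\rangle_\gamma .$$

We add these terms and use $N^2+(1-f)(1-a\Omega\sin^2\vt)=1$. The result is
\begin{equation}\label{B2}
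\begin{split}
\mathcal B_2=\int\Big\{&c_0\varphi^2+c_1\varphi\tau_\psi+c_2\tau\tau_\vt+c_3\tau^2+\mathcal C_2\\
&+N^2\Big[\frac{r-1}S|\nabla\tau|^2+(2\lambda S\sqrt\Gamma-\kappa N^2)|d\tau|^2_\gamma+\kappa\Omega^2\tau_\psi^2-\kappa\lambda^2\tau^2\Big]\Big\}d\sigma,
\end{split}
\end{equation}
where
\begin{align*}
c_0&=\frac{\kappa S(\Gamma-4b^2)}{4\Delta}+g_2,&
c_1&=\frac{2a(\kappa-r\Gamma)}{S\Gamma}-\frac{2\lambda a}{\sqrt\Gamma},\\
c_2&=2\Omega\Lambda\Omega_\vt\Big(\frac{r-1-\kappa N^2}S+\lambda\sqrt\Gamma\Big),&
c_3&=-\Omega_\vt^2\Big((r-1)\Gamma(\Gamma-1)\sin^2\vt+\frac{\kappa\Omega^2\Lambda^2}S\Big).
\end{align*}

\subsection{Proof of Lemma \ref{bdry}}
Norms below are those of $L^2(d\sigma)$. Since $\tau$ has mean zero, $2\|\tau\|^2\le\|\nabla\tau\|^2$.

If $a=0$, then $\dot\mu=0$ on $\Sigma$ and
$$\mathcal B_2\ge\frac r{2N^2}\|\varphi\|^2+N^2\Big(\frac{3-r}{r^2}+2\lambda-r\lambda^2\Big)\|\nabla\tau\|^2,$$
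which is positive for $2<r\le3$.

Let $0<a\le1$. The coefficients in \eqref{B2} are continuous in $r$ at $r=2$, so it suffices to prove the inequality for $r=2$. There
\begin{gather*}
\Delta=a^2,\quad 4\le S\le5,\quad 4b^2\le a^2,\quad 1\le\Gamma\le\tfrac32,\\
S\Gamma=4+a^2+4b^2,\quad\kappa=4+3b^2,\quad \Omega\Lambda\le a .
\end{gather*}

\emph{The main terms in $\tau$.} Put $n=a^2/(4+a^2)$. Then $\frac56n\le N^2\le n$ and $\kappa N^2\le4n\le\frac45$. Also $|\nabla\tau|^2/(S\Gamma)\le|d\tau|^2_\gamma\le|\nabla\tau|^2/S$. So the second line of \eqref{B2} contributes at least
$$\Big[\frac56\Big(\frac1{25}+\frac{0.8}{\sqrt{1.5}}\Big)-0.32\Big]n\,\|\nabla\tau\|^2\ge0.051\,a^2\|\nabla\tau\|^2 .$$

\emph{The coefficient $c_0$.} We have $g_2\ge b^2(1-\frac1{16}-\frac5{128})\ge0$. Moreover
$$S(\Gamma-4b^2)=4+a^2-\frac{4(a^2-y^2)(3+y^2)}{4+y^2}\ge4-2a^2\ge2 .$$
Hence $c_0\ge2/a^2$.

\emph{The coefficient $c_1$.} Here $\kappa-2\Gamma=2-(8/S-1)b^2$ lies in $[\frac74,2]$. So the first term of $c_1/a$ lies in $[\frac7{12},1]$, while $2\lambda/\sqrt\Gamma$ lies in $[0.65,0.8]$. Hence $|c_1|\le0.35\,a$.

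\emph{The terms containing $\Omega_\vt$.} We have $\Omega=4a/B$, where
$$B=S^2\Gamma=(4+a^2)^2-a^4\sin^2\vt\ge16+8a^2\ge24a .$$
Thus $|\Omega_\vt|\le a^3/144$. It follows that $|c_2|\le0.0103\,a^2$ and $|c_3|\le10^{-4}a^2$, and that
$$4|y||\dot\mu|^2\le\tfrac1{64}\varphi^2+2\cdot10^{-4}a^2\tau^2 .$$
For $\mathcal C_2$, put $t=\cos\vt$ and write $a\sin^2\vt\,u=-\sigma_1\tau$, where
$$\sigma_1=\frac{8a^6}{S^2B}\,t(1-t^2)^2,\qquad\frac{8a^6}{S^2B}\le\frac{a^4}{48}.$$
The derivative of $t(1-t^2)^2$ lies in $[-0.8,1]$, and
$$0\le t(1-t^2)^2\,\partial_t\log(S^2B)\le\tfrac{13}{12}\,t^2(1-t^2)^2\le0.17 .$$
So $|\partial_t\sigma_1|\le a^4/48$. Also $|\sigma_1|/\sin\vt\le a^4/144$ and $|\dot\Psi|\le5|\varphi|/a^2$. Therefore
$$\Big|\int\mathcal C_2\,d\sigma\Big|\le\Big(\frac5{48\sqrt2}+\frac5{144}+0.001\Big)\|\varphi\|\|\nabla\tau\|\le0.11\,\|\varphi\|\|\nabla\tau\| .$$

Summing these estimates,
$$\mathcal B_2-4\int|y||\dot\mu|^2d\sigma\ge\frac{1.98}{a^2}\|\varphi\|^2-0.46\,\|\varphi\|\|\nabla\tau\|+0.043\,a^2\|\nabla\tau\|^2 .$$
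The right side is positive definite, because $0.46^2<4\cdot1.98\cdot0.043$. This proves the lemma.\qed

\end{document}
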